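\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\ric}{\operatorname{ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\divv}{\operatorname{div}}
\newcommand{\OO}{\operatorname{O}}

\begin{document}
\title[Inaudibility of curvature integrals]{Inaudibility of all curvature
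integrals other than the heat invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The heat invariant $a_q$ of a closed Riemannian manifold is the integral of a
curvature invariant of order $2q$ and is determined by the Laplace spectrum on
functions. Arias-Marco and Schueth showed that none of the individual summands of
$a_3$ is so determined. We settle the question for all orders and all linear
combinations: The integral of a curvature invariant of order $2q$ is determined by
the spectrum if and only if it is a constant multiple of $a_q$. Any other such
integral differs on two isospectral metrics on $S^n$, and also on $T^n$, for each
$n\ge 2q+3$, and the metrics can be chosen arbitrarily close to the standard one.
Moreover, spheres of high dimension carry isospectral deformations along which the
curvature integrals up to a given order vary freely, subject only to the constancy
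of the heat invariants.
\end{abstract}

\maketitle

\section{Introduction}
\noindent
The spectrum of the Laplace operator $\Delta_g$ on functions of a closed Riemannian
manifold $(M,g)$ determines the \emph{heat invariants} $a_q(g)$, defined by
$$\operatorname{Tr}e^{-t\Delta_g}\sim(4\pi t)^{-\dim M/2}
\textstyle\sum_{q\ge0}a_q(g)t^q,\qquad t\searrow0.$$
Each $a_q$ is a \emph{curvature integral of order $2q$}. By this we mean a functional
$\Phi(g)=\int_MP\,d\!\vol_g$, where $P$ is an invariant polynomial in the curvature
tensor $R$ and its covariant derivatives whose terms involve $2q$ derivatives of the
metric; see~\cite{Gi}. We call $\Phi$ \emph{audible} if it has the same value on any
two isospectral closed manifolds. For $q\le1$ every curvature integral of order $2q$
is a multiple of $a_q$. From $q=2$ on there are others, and one would like to know
which of them are audible.

Fegan and Gilkey~\cite{FG} proved that the asymptotics of
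$\operatorname{Tr}(A(\Delta)e^{-tB(\Delta)})$, for polynomials $A$ and $B$, contain
nothing beyond the heat invariants. This does not exclude other ways of reading a
curvature integral off the spectrum; to do so, one needs isospectral manifolds with
different local geometry. Schueth \cite{S1,S2} found such examples for
$\int\scal^2$, $\int|\ric|^2$, $\int|R|^2$ and $\int(\Delta\scal)^2$, and examples of
Gordon and Szab\'o~\cite{GS} take care of $\int|\nabla\scal|^2$. The closest
predecessor of the present paper is~\cite{AS}, where Arias-Marco and Schueth proved
inaudibility of twelve integrals of order six, among them the ten summands of $a_3$.
They pointed out that the same question can be asked for any other linear combination
of these summands.

Our purpose is to answer this question in every order. We prove the following:

\smallskip
$\bullet$ A curvature integral of order $2q$ is audible if and only if it is a
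constant multiple of $a_q$. If it is not, then for every $n\ge2q+3$ it distinguishes
two isospectral metrics on $S^n$ arbitrarily close to the round metric, and two on
$T^n$ arbitrarily close to the flat metric (Theorem~\ref{thm:main}).

$\bullet$ Given $N$, every sphere of sufficiently high dimension carries a smooth
isospectral family of metrics along which the curvature integrals of order at most
$2N$ fill an open subset of the affine space obtained by fixing $a_0,\dots,a_N$
(Theorem~\ref{thm:deform}).

$\bullet$ Every audible polynomial in curvature integrals is a polynomial in the heat
invariants (Corollary~\ref{cor:poly}).

\smallskip
Our isospectral metrics come from Gordon's torus method \cite{Go1,Go2}, in the form
given by Schueth~\cite{S3}. As in \cite{GGSWW,S2}, the isometries required by this
method act on a sphere factor, and as in~\cite{S3} the metric is changed only on a
small set. Instead of computing curvature on particular examples, we extract from the
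method one identity for the second variation of an audible curvature integral, and
then find all its solutions. For this we write curvature integrals as phase space
integrals indexed by graphs and expand them at a minimum of the Hamiltonian. Both
devices are modelled on the semiclassical calculus of trace invariants; compare
\cite{Gr,GW,GPU}.

The paper has the following structure. Section~\ref{sec:prelims} recalls the torus
method and introduces graph polynomials. In Section~\ref{sec:exchange} we construct
isospectral pairs and derive the identity just mentioned, which we call the exchange
condition. In Section~\ref{sec:phase} we show that its solutions are phase space
integrals, and we translate their invariance under diffeomorphisms into pointwise
identities. Section~\ref{sec:main} solves these identities and contains the main
theorems. The lengthy proof of one algebraic proposition is given in the Appendix.

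\section{Preliminaries}\label{sec:prelims}
\noindent
By Weyl's theorem, a curvature invariant of order $2q$ is a linear combination of
complete contractions of tensors $\nabla^{k_1}R\otimes\dots\otimes\nabla^{k_\nu}R$
with $\sum(k_i+2)=2q$. We always regard it as such a combination. It is then defined
in all dimensions and does not change under products with flat manifolds. Equality and
linear independence of curvature integrals refer to their values on all closed
Riemannian manifolds. Note that $a_q\ne0$, since $a_q=\vol/q!$ on the unit sphere $S^3$.

We write $T^n=\R^n/\Z^n$ and call a metric on $T^n$ \emph{unimodular} if
$\det(g_{ij})\equiv1$.

\begin{lemma}\label{lem:zero}
A curvature integral $\Phi$ of order $2q$ is zero in each of the following cases:
\begin{itemize}
\item[(i)] Its first variation vanishes for all compactly supported variations of
metrics on open subsets of $\R^n$, for all $n$.
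\item[(ii)] It vanishes on all unimodular metrics on $T^n$, for all $n$.
\end{itemize}
\end{lemma}

\begin{proof}
In case (i), $\Phi$ is constant on the set of metrics of any closed manifold. Its
value on the product of $(M,g)$ with a circle of length $L$ is $L\Phi(g)$, so
$\Phi(g)=0$. By Moser's theorem~\cite{Mo}, two volume forms of equal total mass on
$T^n$ are related by a diffeomorphism. Hence every metric on $T^n$ is homothetic to a
unimodular one, and (ii) implies~(i).
\end{proof}

Let $T^2$ act effectively and isometrically on a closed connected manifold $(M,g)$,
with generating vector fields $Z_1,Z_2$. Let $\eta=(\eta_1,\eta_2)$ be a pair of
invariant $1$-forms which vanish on $Z_1$ and $Z_2$. We denote by
$g[\eta]=g[\eta_1,\eta_2]$ the metric in which a vector $X$ has the length
$|X+\eta_1(X)Z_1+\eta_2(X)Z_2|_g$. It has the same volume element as $g$.

\begin{proposition}[{\cite[Theorem 1.6]{S3}}]\label{prop:torus}
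Let $\eta,\eta'$ be two such pairs. Suppose that for each $\mu\in\Z^2$ some isometry of
$g$ commuting with $T^2$ pulls $\mu_1\eta_1'+\mu_2\eta_2'$ back to
$\mu_1\eta_1+\mu_2\eta_2$. Then $g[\eta]$ and $g[\eta']$ are isospectral.
\end{proposition}

Now let $(x,p)$ be the standard coordinates on the cotangent bundle of $T^n$ or $\R^n$,
and put
$$\{f,h\}=\textstyle\sum_i(\partial_{x_i}f\,\partial_{p_i}h
-\partial_{p_i}f\,\partial_{x_i}h),\qquad
\divv f=\sum_i\partial_{x_i}\partial_{p_i}f.$$
Let $\cU^k$ be the space of smooth functions which are polynomials of degree at most
$k$ in $p$, and let $\cH=\{H\in\cU^1\mid\divv H=0\}$. We identify a metric $g$ with
$\sigma=\sum g^{ij}p_ip_j\in\cU^2$.

\begin{definition}
Consider a finite directed graph, possibly with loops and multiple edges, and place
$\sigma\in\cU^2$ at each vertex. Give each edge an index $i$, apply $\partial_{p_i}$ at
its tail and $\partial_{x_i}$ at its head, multiply over the vertices, and sum over all
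indices. A linear combination $\cG(\sigma)$ of such expressions, with coefficients
independent of $n$, is a \emph{graph polynomial}. In a \emph{marked} graph polynomial
$\cG(\sigma;f)$, one vertex of each graph carries a function $f$ instead of $\sigma$.
Unmarked vertices are never allowed to be isolated. If they all have valence at least
two, $\cG$ is called \emph{reduced}. We write $\cG_v$ for the part of $\cG$ with $v$
unmarked vertices. If the part of $\sigma$ of degree two in $p$ is positive definite,
we put
$$\av{\cG}_\sigma=\pi^{-n/2}\int_{T^n\times\R^n}e^{-\sigma}\,\cG\,dx\,dp.$$
\end{definition}

We discard graphs in which more than two edges start at one unmarked vertex, since
they vanish on $\cU^2$.

\begin{remark}\label{rem:graphs}
(i) Graph polynomials commute with translations and with the action of
$\operatorname{GL}(n,\R)$ on $T^*\R^n$.

(ii) If the functions at the vertices do not depend on $x_i$, then no edge with index
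$i$ contributes. So $p_i$ is merely a parameter.

(iii) An unmarked vertex of valence one is a factor $\partial\sigma$, and
$\av{\partial\sigma\cdot h}_\sigma=\av{\partial h}_\sigma$. This replaces a nonreduced
graph by graphs with fewer vertices and equally many edges. By iteration, every graph
polynomial has the same integrals as a reduced one.
\end{remark}

\section{Isospectral metrics and the exchange condition}\label{sec:exchange}
\noindent
From now on $q\ge1$, and $\Phi$ is a curvature integral of order $2q$.

\begin{definition}
Let $U\subset\R^m$ be open, let $g$ be a $T^2$-invariant metric on $U\times T^2$, and
let $\alpha,\beta$ be compactly supported $1$-forms on $U$. We put
$$B_\Phi(g;\alpha,\beta)=\partial_s\partial_t\big|_{s=t=0}
\bigl(\Phi(g[s\alpha,t\beta])-\Phi(g[t\beta,s\alpha])\bigr),$$
where the integrals are taken over a compact set containing the supports. We say that
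$\Phi$ satisfies the \emph{exchange condition} if $B_\Phi=0$ for all $m$.
\end{definition}

Integration by parts gives $B_\Phi=\int_U\av{\alpha,D\beta}$ for a differential
operator $D$. So the condition is local, and it holds equally with $T^m$ in place of
$U$. Taking products with circles, we see that if $B_\Phi$ vanishes for some $m$, then
it vanishes for all smaller $m$. The converse below uses the index counting familiar
from~\cite{Gi}.

\begin{lemma}\label{lem:stable}
If $B_\Phi=0$ for $m=2q$, then $\Phi$ satisfies the exchange condition.
\end{lemma}

\begin{proof}
Let $m>2q$ and write $g=g_U+\sum h_{ab}(d\theta_a+A_a)(d\theta_b+A_b)$. The function
$\av{\alpha,D\beta}$, formed with respect to $g_U$, is natural under diffeomorphisms of
$U$. It does not change if exact forms are added to $A_1$, $A_2$ or $\beta$. We may thus
use normal coordinates for $g_U$ at a given point, and assume that $A_1,A_2,\beta$
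vanish on the radial vector field.

At that point, $\av{\alpha,D\beta}$ is an $\OO(m)$-invariant polynomial in $\alpha$ and
in the derivatives of positive order of $g_U,A_a,\beta,h_{ab}$, with coefficients
depending on $h$. It is linear in $\alpha$, and each monomial contains $2q$
derivatives. (The linear relations among these variables involve only permutations of
indices.) A factor with $k\ge1$ derivatives has at most $2k$ indices from
$\{1,\dots,m\}$, because the first derivatives of $g_U$ vanish. So each monomial has at
most $4q+1$ indices. By invariance under coordinate reflections, each value occurs an
even number of times among them. Hence each monomial involves at most $2q$ coordinates.
The sum of the monomials involving only $2q$ given coordinates is the value of our
polynomial on a product with the euclidean space $\R^{m-2q}$, which is zero by
assumption.
\end{proof}

\begin{proposition}\label{prop:exchange}
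Let $n\ge2q+3$, let $(M,g_0)$ be the standard torus $T^n$ or the round sphere $S^n$, and
let $\cN$ be a $C^\infty$-open neighborhood of $g_0$. If $\Phi(g)=\Phi(g')$ for all
isospectral $g,g'\in\cN$, then $\Phi$ satisfies the exchange condition.
\end{proposition}

\begin{proof}
The group $T^2\times\OO(2)$ acts isometrically on $M$; for the sphere, use the three
complex coordinates of $S^n\subset\C^3\times\R^{n-5}$. There is an invariant open subset
$U\times T^2\times S^1$, with $U\subset\R^{n-3}$, on which the action is the obvious
one. Let $y$ be the angle on $S^1$. Consider an invariant metric $\hat g$ on $M$. On
our subset it has the form $g+w^2dy^2$, where $g$ is a $T^2$-invariant metric on
$U\times T^2$ and $w$ is a positive function on $U$. Let
$$\eta^\pm=s\alpha\cdot(\cos y,\sin y)\pm t\beta\cdot(-\sin y,\cos y),$$
extended by zero. For $\mu=|\mu|(\cos\vartheta,\sin\vartheta)$ we have
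$$\mu_1\eta^\pm_1+\mu_2\eta^\pm_2
=|\mu|\bigl(s\alpha\cos(y-\vartheta)\mp t\beta\sin(y-\vartheta)\bigr),$$
and the reflection $y\mapsto2\vartheta-y$ interchanges these two forms. By
Proposition~\ref{prop:torus}, $\hat g[\eta^+]$ and $\hat g[\eta^-]$ are isospectral.
For $\hat g\in\cN$ it follows that
\begin{equation}\label{eq:pm}
\partial_s\partial_t\big|_{s=t=0}
\bigl(\Phi(\hat g[\eta^+])-\Phi(\hat g[\eta^-])\bigr)=0.
\end{equation}
The left side equals $\int_U\av{\alpha,D'\beta}$, where the coefficients of the
differential operator $D'$ are real analytic functions of a finite jet of $(g,w)$.
They vanish on an open set of jets, hence identically. So \eqref{eq:pm} holds for all
$g$ and $w$.

Now let $w$ be a constant $L$, divide \eqref{eq:pm} by $L$, and let $L\to\infty$. Terms
in which $\cos y$ or $\sin y$ is differentiated are $O(1/L)$. If $Q$ denotes the
Hessian of $\eta\mapsto\Phi(g[\eta])$ at $0$, the limit is therefore
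$$2\int_0^{2\pi}Q\bigl((\alpha\cos y,\alpha\sin y),(-\beta\sin y,\beta\cos y)\bigr)dy
=2\pi B_\Phi(g;\alpha,\beta).$$
Thus $B_\Phi=0$ for $m=n-3\ge2q$, and Lemma~\ref{lem:stable} applies.
\end{proof}

\section{Curvature integrals as phase space integrals}\label{sec:phase}
\noindent
We say that a graph polynomial $\cG$ \emph{represents} $\Phi$ if it is reduced, all its
graphs have $2q$ edges, and $\Phi(\sigma)=\av{\cG}_\sigma$ for all unimodular metrics
$\sigma$ on all $T^n$.

\begin{proposition}\label{prop:rep}
If $\Phi$ satisfies the exchange condition, then it is represented by a graph
polynomial.
\end{proposition}

\begin{proof}
We first treat the differential $d\Phi$. A tangent vector to the space of unimodular
metrics is a function $\tau=\sum\tau^{ij}p_ip_j$ with $\sum g_{ij}\tau^{ij}=0$. We
consider $1$-forms $\omega(\tau)=\int L\,dx$ on this space, where $L$ is a linear
combination, independent of $n$, of complete contractions with respect to $g$ of
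\begin{equation}\label{eq:L}
\tau\otimes\partial^{k_1}g^{-1}\otimes\dots\otimes\partial^{k_d}g^{-1},\qquad
k_i\ge1,\quad\textstyle\sum k_i=2q.
\end{equation}
We call $d\le2q$ the length of the term. The form $d\Phi$ is of this kind. By Gaussian
integration in $p$, so is $\omega^{\cG}(\tau)=\av{\cG(\sigma;\tau)}_\sigma$ for each
marked graph polynomial $\cG$ with $2q$ edges, none of which ends at the marked vertex.

Both $d\Phi$ and $\omega^{\cG}$ have the following property.
\begin{itemize}
\item[(X)] Let $g$ be a $T^2$-invariant unimodular metric on $T^n\times T^2$ depending
on parameters $r_3,\dots,r_l$. Then the pullbacks of $\omega$ by the two families
$g[r_1\alpha,r_2\beta]$ and $g[r_2\beta,r_1\alpha]$ have the same Taylor coefficient of
$(\prod_{j\ne i}r_j)\,dr_i$, for each $i\in\{1,\dots,l\}$.
\end{itemize}
For $d\Phi$ this coefficient is $\partial_{r_1}\cdots\partial_{r_l}\Phi$, so (X) follows
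from the exchange condition. For $\omega^{\cG}$, let $\mu_1,\mu_2$ be the momenta on
$T^2$. The metric $g[\eta]$ is the function $\sigma(x,p-\mu_1\eta_1-\mu_2\eta_2,\mu)$.
By Remark~\ref{rem:graphs}(ii), both pullbacks are integrals over $\mu$, and the two
integrands arise from one and the same $1$-form by substituting $(\mu_1r_1,\mu_2r_2)$,
resp.\ $(\mu_2r_1,\mu_1r_2)$, for $(r_1,r_2)$. Either substitution multiplies the
coefficient in question by $\mu_1\mu_2$.

Suppose that $\omega=d\Phi-\omega^{\cG}$ can be written with terms of length at least
$d$. We show how to achieve $d+1$ by changing $\cG$. The coefficient of
$r_1\cdots r_d\,dr_0$ in the pullback of $\omega$ by a family through the flat metric
depends only on the first order variations $\tau_0,\dots,\tau_d$ of the family, and is
multilinear in them. Evaluate it on
$$\tau_i=(\eps_i\cdot p)^2e^{\xi_i\cdot x},\qquad\eps_i\in\C^n,\quad
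\eps_i\cdot\eps_i=0,\quad\xi_i\in2\pi\sqrt{-1}\,\Z^n,\quad\xi_0=-\xi_1-\dots-\xi_d.$$
The result is a polynomial $A$ in the products $\xi_i\cdot\xi_j$ $(i,j\ge1)$,
$\eps_i\cdot\xi_j$ $(j\ge1)$ and $e_{ij}=\eps_i\cdot\eps_j$ $(i\ne j)$, which are
independent variables for large $n$. It is symmetric in the labels $1,\dots,d$ and
quadratic in each $\eps_i$, and each of $\xi_1,\dots,\xi_d$ occurs in every monomial.

Let $i\ne j$ and $a,b\notin\{i,j\}$. Apply (X) with $\alpha=\eps_ie^{\xi_i\cdot x}$ and
$\beta=\eps_je^{\xi_j\cdot x}$ in the places $i$ and $j$. In the places $a$ and $b$,
replace the factors $(\eps\cdot p)^2$ by $(\eps_a\cdot p)\mu_1$ and
$(\eps_b\cdot p)\mu_2$, or by $\mu_1\mu_2$ if $a=b$. All these variations are
trace-free, and we obtain
$$\frac{\partial^2A}{\partial e_{ia}\,\partial e_{jb}}
=\frac{\partial^2A}{\partial e_{ja}\,\partial e_{ib}}.$$
Expand $A=\sum_\Gamma A_\Gamma e^\Gamma/\Gamma!$ in the $e_{ij}$, viewing the
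multi-index $\Gamma$ as a loopless multigraph on $\{0,\dots,d\}$. Then $A_\Gamma$ does
not change when two edges $ia,jb$ are switched to $ja,ib$ without creating a loop.

It is classical that such switches connect any $\Gamma,\Gamma'$ with the same valences.
Indeed, by induction it suffices to produce a common edge. If there is none, choose
edges $ia$ of $\Gamma$, $ib$ of $\Gamma'$, and $bj$ of $\Gamma$. If $j\ne a$, switch
$ia,jb$ in $\Gamma$. If $j=a$, choose an edge $ca$ of $\Gamma'$; then $c\ne i,b$, and we
switch $ib,ca$ in $\Gamma'$ to $cb,ia$.

So $A_\Gamma$ depends only on the valences $k_0,\dots,k_d$. By Wick's formula, the sum
of $e^\Gamma/\Gamma!$ over all $\Gamma$ with these valences is a constant multiple of
$\pi^{-n/2}\int e^{-|p|^2}\prod(\eps_i\cdot p)^{k_i}dp$. Hence $A$ is a linear
combination of such integrals, multiplied by monomials in the $\xi_i\cdot\xi_j$ and
$\eps_i\cdot\xi_j$. With each monomial we associate a graph on $\{0,\dots,d\}$, marked
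at $0$. It has an edge from $i$ to $j$ for each factor $\eps_i\cdot\xi_j$, and an
additional vertex with edges to $i$ and $j$ for each factor $\xi_i\cdot\xi_j$. The
$1$-form of this graph has only terms of length $d$. Its polynomial is, up to a nonzero
constant, the symmetrization of the given term of $A$. By adding a combination of these
graphs to $\cG$ we can thus achieve $A=0$.

Now every term of length $d$ contains the trace of $\tau$, which is zero, or a factor
$\sum g_{ij}\partial^kg^{ij}$. Differentiating $\sum g_{ij}\partial g^{ij}=0$ expresses
the latter by products of at least two differentiated factors. So only terms of length
at least $d+1$ remain. After at most $2q$ steps we have $d\Phi=\omega^{\cG}$.

Finally, the metric $c\sigma+c^{-n}p_0^2$ on $T^{n+1}$ is unimodular, and $\Phi$ has the
value $c^q\Phi(\sigma)$ on it. Therefore $q\Phi(\sigma)$ is the value of $\omega^{\cG}$
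at $\sigma+p_0^2$ on $\tau=\sigma-np_0^2$. A graph whose marked vertex is not isolated
contributes the integral of the same graph without the mark. Any other graph has the
form $\tau\,\cG'(\sigma)$ with $\cG'$ homogeneous of some degree $l$ in $p$, and it
contributes $\av{(\sigma-\frac n2)\cG'}_\sigma=\frac l2\av{\cG'}_\sigma$. We conclude by
Remark~\ref{rem:graphs}(iii).
\end{proof}

The advantage of $\cG$ is that it makes sense for all $\sigma\in\cU^2$, including
inhomogeneous and degenerate ones. Define the marked graph polynomial
$$\delta\cG(\sigma;H)=d\cG_\sigma(\{H,\sigma\})-\{H,\cG(\sigma)\}.$$
Since $\int\{H,e^{-\sigma}\cG\}\,dx\,dp=0$, the derivative of $\av{\cG}_\sigma$ in the
direction $\{H,\sigma\}$ is $\av{\delta\cG}_\sigma$.

\begin{proposition}\label{prop:pointwise}
Let $\cG$ represent $\Phi$. Let $\cD$ be a reduced marked graph polynomial with $2q+1$
edges such that $\av{\cD}_\sigma=\av{\delta\cG}_\sigma$ for all $\sigma$ and all
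$H\in\cH$. Then $\cD_v(\sigma;H)=0$ for all $v>q$, $\sigma\in\cU^2$ and $H\in\cH$.
\end{proposition}

\begin{proof}
Fix a unimodular metric $g$ and a divergence-free vector field $X$ on $T^n$. For a pair
$B=(A,\phi)$ of a $1$-form and a function, and for another function $V$, let
$$\sigma=|p-A|_g^2+V,\qquad H=X\cdot p+\phi,\qquad r(B,V)=\av{\cD(\sigma;H)}_\sigma.$$
The substitution $p\mapsto-p$ shows that $r$ is even in $B$. Also,
$r(B,V+t)=e^{-t}r(B,V)$ for constants $t$.

Let $B_1,\dots,B_k$ be such pairs, and let $S$ be a function on $T^n$ with values in the
trace-free symmetric $k\times k$ matrices. Then $|p-\sum\mu_aA_a|^2_g+e^S(\mu,\mu)$ is a
unimodular metric on $T^{n+k}$, and $X\cdot p+\sum\mu_a\phi_a$ is a divergence-free
vector field. Its flow preserves $\Phi$ and unimodularity. By
Remark~\ref{rem:graphs}(ii),
\begin{equation}\label{eq:r}
\int_{\R^k}r\bigl(\textstyle\sum\mu_aB_a,\,e^S(\mu,\mu)\bigr)\,d\mu=0.
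\end{equation}
In particular $r(0,0)=0$. Write the linear term of $V\mapsto r(0,V)$ as $-\int cV\,dx$.
Taking $V$ constant gives $\int c\,dx=0$. We claim that
\begin{equation}\label{eq:c}
r(B,V)=\textstyle\int e^{-V}c\,dx.
\end{equation}

The difference of the two sides again satisfies \eqref{eq:r}. It is analytic on
finite-dimensional subspaces and has no constant or linear term. Suppose it is nonzero.
Let $r'\ne0$ be a bihomogeneous part of its Taylor term of lowest order, of degree $a$
in $B$ and $b$ in $V$. Then $a$ is even and $a+b\ge2$. Polarizing the lowest order term
of \eqref{eq:r}, we find
$$r'(B_1,\dots,B_a;V_1,\dots,V_b)\cdot
\textstyle\int e^{-|\mu|^2}l_1\cdots l_a\,S_1\cdots S_b\,d\mu=0$$
for all linear forms $l_i$ and trace-free quadratic forms $S_j$ on $\R^k$. But the
product $l_1\cdots S_b$ can be made a nonzero square. For $b\ge2$ let the $S_j$ be
$\mu_1\mu_2,\mu_2\mu_3,\dots,\mu_b\mu_1$; for $b=1$ let $S_1=\mu_1\mu_2$ and
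$l_1=\mu_2$; in all cases let the remaining $l_i$ be $\mu_1$. This contradiction proves
\eqref{eq:c}.

Now suppose that the largest $v$ for which $\cD_v$ does not vanish identically
satisfies $v>q$. Let $V\ge0$ have just one zero, and let this zero be nondegenerate.
Then $\sigma$ has a single, nondegenerate zero $z$. Rescaling $p$ gives
$$r(B/\eps,V/\eps^2)=\sum_{v'\le v}\eps^{2q-2v'-n}\,\pi^{-n/2}
\int e^{-\sigma/\eps^2}\cD_{v'}(\sigma;H)\,dx\,dp.$$
By Laplace's method this is $\eps^{n+2q-2v}\bigl(C\,\cD_v(\sigma;H)(z)+o(1)\bigr)$ as
$\eps\searrow0$, with $C>0$. By \eqref{eq:c} it is $O(\eps^n)$. Hence
$\cD_v(\sigma;H)(z)=0$.

The value of $\cD_v$ at a point is a polynomial in the jets of $\sigma$ and $H$, and it
does not involve the $1$-jet of $\sigma$. So it vanishes at every point and for every
$V$, provided that $g$ is unimodular. An arbitrary metric $g$ becomes unimodular if we
add a coordinate and a suitable term $w(x)p_0^2$. At $p_0=0$ this has no effect, by
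Remark~\ref{rem:graphs}(ii). Finally, polynomiality removes the assumption that $g$ is
positive definite. Thus $\cD_v$ vanishes identically, contrary to the choice of $v$.
\end{proof}

\section{Audible curvature integrals}\label{sec:main}
\noindent
Let $\cU^k_m\subset\cU^k$ and $\cH_m\subset\cH$ consist of the polynomials which are
homogeneous of degree $m$ in $(x,p)$. We now evaluate reduced graph polynomials at the
origin, on polynomials $\sigma=\sigma_2+\sigma_3+\dots$ with $\sigma_m\in\cU^2_m$. A
vertex of valence $m$ then sees only $\sigma_m$. A connected graph all of whose vertices
have valence two will be called a \emph{cycle}.

\begin{definition}
A reduced graph polynomial $I$ is \emph{invariant} if $dI_\sigma(\{H,\sigma\})=0$ for
all such $\sigma$ and all $H\in\cH_m$ with $m\ge2$, in every dimension.
\end{definition}

\begin{proposition}\label{prop:quadratic}
If $I$ is invariant, then $I(\sigma)=I(\sigma_2)$ for all $\sigma$.
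\end{proposition}

The proof is given in the Appendix.

Let $\cG$ represent $\Phi$. Its graphs have at least $q$ vertices, as at most two edges
start at each vertex. They have at most $2q$ vertices, with equality exactly for unions
of cycles. So $f:=\cG_{2q}$ is a function of $\sigma_2$. We put
$$N_i=x_ip_i,\qquad F(\lambda)=f\bigl(\textstyle\sum\lambda_iN_i\bigr),\qquad
\pi_k=\frac1k\sum\lambda_i^k.$$
Then $F$ is homogeneous of degree $2q$, and it is a polynomial in the $\pi_k$ whose
coefficients do not depend on $n$.

\begin{lemma}\label{lem:F}
The function $f$ is invariant, and $F$ involves only the $\pi_k$ with even $k$. If
$F=0$, then $\Phi=0$.
\end{lemma}

\begin{proof}
If all $\cG_v$ vanish, then $\Phi=0$ by Lemma~\ref{lem:zero}, and there is nothing to
prove. Otherwise let $v$ be maximal with $\cG_v\ne0$.

Suppose $v>q$. Reduce $\delta\cG$ by Remark~\ref{rem:graphs}(iii). The part of the
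result with $v$ unmarked vertices agrees with $\delta\cG_v$ at critical points of
$\sigma$. By Proposition~\ref{prop:pointwise}, $\cG_v$ is invariant. By
Proposition~\ref{prop:quadratic} it follows that $v=2q$, since a graph with fewer
vertices vanishes on $\sigma_2$.

Suppose $v=q$. Then two edges start at every vertex, so $\cG$ is a differential
polynomial in the $g^{ij}$ alone. For an arbitrary metric $\sigma$ on $T^n$, the number
$\Psi(\sigma)=\int\cG\,dx$ is the value of $\Phi$ on the unimodular metric of the form
$\sigma+w(x)p_0^2$. So $\Psi$ is invariant under diffeomorphisms preserving $dx$. Define
$I$ by $d\Psi_\sigma(h\sigma)=\int hI(\sigma)\,dx$ for all functions $h$ on $T^n$. Then
$I$ commutes with these diffeomorphisms. Integration by parts shows that $I$ is again a
graph polynomial with $q$ vertices, at each of which two edges start. Hence $I$ is
invariant, and $I=0$ by Proposition~\ref{prop:quadratic}. Taking $h=1$ gives $q\Psi=0$,
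so $\Phi=0$.

We have shown that $f$ is invariant, and that $f=0$ implies $\Phi=0$. Using
$H\in\cU^0_2$, we see that $f$ is unchanged by the substitutions $p\mapsto p+Sx$ with
$S$ symmetric. Every quadratic form near $x\cdot p$ is obtained by such a substitution
from one with $\partial_x^2\sigma_2=0$; this follows from the inverse function theorem.
On forms of the latter kind, $f$ depends only on the matrix
$\partial_x\partial_p\sigma_2$, because a cycle has equally many sources and sinks. As
diagonalizable matrices are Zariski dense, $F=0$ implies $f=0$. Finally,
$p_1\mapsto p_1-\lambda_1x_1$ transforms $\lambda_1N_1+p_1^2$ into
$-\lambda_1N_1+p_1^2$. So $F$ is even in each $\lambda_i$.
\end{proof}

\begin{lemma}\label{lem:recursion}
With $\partial_k=\partial/\partial\pi_k$ we have, for all even $k\ge4$,
\begin{equation}\label{eq:euler}
(k+1)\,\partial_kF=\textstyle\sum_{a+b=k}\partial_a\partial_bF.
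\end{equation}
\end{lemma}

\begin{proof}
We may assume $q\ge2$, so that $2q-1>q$. Let subscripts denote Taylor components at an
arbitrary point. The quadratic part of $\{H,\sigma\}$ is
$\{H_1,\sigma_3\}+\{H_2,\sigma_2\}+\{H_3,\sigma_1\}$. Under $df$, the first summand gives
$\{H,f\}$, and the second gives zero for $H\in\cH$. So
$\delta f=df(\{H_3,\sigma_1\})$. By Remark~\ref{rem:graphs}(iii), this has the same
integrals as
$$E(\sigma;H)=\textstyle\sum_i\bigl(d^2f(\partial_{x_i}H_3,\partial_{p_i}\sigma_3)
-d^2f(\partial_{p_i}H_3,\partial_{x_i}\sigma_3)\bigr),$$
which is reduced and has $2q-1$ unmarked vertices. Apply
Proposition~\ref{prop:pointwise} with $v=2q-1$. For $\sigma=\sigma_2+\sigma_3$ and
$H\in\cH_3$ with $\{H,\sigma_2\}=0$ it yields
\begin{equation}\label{eq:sub}
d\cG_{2q-1}(\{H,\sigma_3\})+E(\sigma;H)=0.
\end{equation}

Let $\sigma_2=\sum\lambda_iN_i$, with $n$ so large that $\lambda_1,\lambda_2,\lambda_3$
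and $\pi_1,\dots,\pi_{2q}$ are independent. Write $F_i$, $F_{ij}$ for the derivatives of
$F$ with respect to the $\lambda_i$. For $i\ne j$ let $U_{ij}=d\cG_{2q-1}(N_iN_j)$. Only
graphs with one vertex of valence four and all others of valence two contribute to
this. Hence $U_{ij}$ does not depend on $\sigma_3$ and is, like $F_{ij}$, a universal
polynomial in $\lambda_i$, $\lambda_j$ and the $\pi_k$.

First take an additional coordinate with $\lambda_0=0$, and let $H=x_0(N_1-N_2)$,
$\sigma_3=p_0N_3$. Then \eqref{eq:sub} reads $U_{13}+F_{13}=U_{23}+F_{23}$. So
$C:=U_{ij}+F_{ij}$ is a polynomial in the $\pi_k$ alone.

Next, differentiate $df(\{H,\sigma_2\})=0$ for $H=x_ix_j$ in the direction $p_ip_j$, and
for $H=x_ip_j$ in the direction $x_jp_i$. This gives
$$d^2f(x_ix_j,p_ip_j)=-\frac{F_i+F_j}{\lambda_i+\lambda_j},\qquad
d^2f(x_ip_j,x_jp_i)=\frac{F_i-F_j}{\lambda_i-\lambda_j},$$
where the quotients are polynomials. Now let $\lambda_3=\lambda_1+\lambda_2$,
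$H=x_1x_2p_3$ and $\sigma_3=p_1p_2x_3$. Then $\{H,\sigma_2\}=0$ and
$\{H,\sigma_3\}=N_1N_3+N_2N_3-N_1N_2$, so \eqref{eq:sub} becomes
$$C+F_{12}-F_{13}-F_{23}+\frac{F_1-F_3}{\lambda_1-\lambda_3}
+\frac{F_2-F_3}{\lambda_2-\lambda_3}+\frac{F_1+F_2}{\lambda_1+\lambda_2}=0.$$
We have $F_i=\sum_k\lambda_i^{k-1}\partial_kF$, with even $k$ only. For
$(\lambda_1,\lambda_2,\lambda_3)=(t,-t,0)$ we therefore get
$$C+\textstyle\sum_k(k+1)t^{k-2}\partial_kF-\sum_{a,b}t^{a+b-2}\partial_a\partial_bF=0.$$
Comparing the coefficients of $t^{k-2}$ gives \eqref{eq:euler}.
\end{proof}

\begin{remark}
The homogeneous parts of $\prod_i(\lambda_i/2)/\sinh(\lambda_i/2)$, the function known
from the heat trace of the harmonic oscillator, solve \eqref{eq:euler}. For them it
amounts to Euler's relation $(k+1)\zeta(k)=2\sum\zeta(a)\zeta(b)$, the sum being taken
over positive even $a,b$ with $a+b=k$.
\end{remark}

\begin{theorem}\label{thm:main}
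Let $\Phi$ be a curvature integral of order $2q\ge2$. Let $n\ge2q+3$, and let $\cN$ be
any $C^\infty$-neighborhood of the standard metric on $S^n$ or on $T^n$. Then the
following are equivalent:
\begin{itemize}
\item[(a)] $\Phi=c\,a_q$ on all closed Riemannian manifolds, for some $c\in\R$.
\item[(b)] $\Phi$ is audible.
\item[(c)] $\Phi(g)=\Phi(g')$ for all isospectral $g,g'\in\cN$.
\item[(d)] $\Phi$ satisfies the exchange condition.
\end{itemize}
\end{theorem}

\begin{proof}
Clearly (a)$\Rightarrow$(b)$\Rightarrow$(c), and (c)$\Rightarrow$(d) is
Proposition~\ref{prop:exchange}. In particular, $a_q$ satisfies (d).

With a representing graph polynomial $\cG$ we associate the number
$\gamma(\cG)=\partial_2^qF$, which is linear in $\cG$. By \eqref{eq:euler} and
induction, $\partial_kF$ is a multiple of $\partial_2^{k/2}F$ for every even $k$. So
every coefficient of $F$ is a multiple of $\gamma(\cG)$. By Lemma~\ref{lem:F},
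$\gamma(\cG)=0$ implies that the curvature integral represented by $\cG$ is zero.

Now assume (d). By Proposition~\ref{prop:rep}, $\Phi$ and $a_q$ are represented by some
$\cG$ and $\cG'$. Since $a_q\ne0$, we have $\gamma(\cG')\ne0$. Choose $c$ with
$\gamma(\cG-c\,\cG')=0$. Then $\Phi-c\,a_q=0$.
\end{proof}

For $q=3$, this says that a linear combination of the ten summands of $a_3$ is audible
only if it is proportional to $a_3$, and that examples exist in each dimension $n\ge9$.
It also shows that every nonzero curvature integral of order $2q$ which vanishes on
$S^3$ is inaudible, for instance $\int|\nabla^jR|^2$ for each $j\ge1$.

We now show that all inaudible curvature integrals can be varied simultaneously.

\begin{theorem}\label{thm:deform}
Let $N\ge2$, and extend $a_0,\dots,a_N$ by $\Psi_1,\dots,\Psi_k$ to a basis of the span
of the curvature integrals of order at most $2N$. For every sufficiently large $n$ there
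is a smooth family of metrics $g_{r,s}$ on $S^n$, with $(r,s)$ near $0$ in
$\R^{N+1}\times\R^k$, such that:
\begin{itemize}
\item[(i)] The spectrum of $g_{r,s}$ does not depend on $s$.
\item[(ii)] The map $(r,s)\mapsto(a_0,\dots,a_N,\Psi_1,\dots,\Psi_k)(g_{r,s})$ is a
diffeomorphism onto an open set.
\end{itemize}
\end{theorem}

\begin{proof}
Rescaling the metric separates terms of different orders. So the $B_{\Psi_i}$ are
linearly independent by Theorem~\ref{thm:main}, and the first variations of
$a_0,\dots,a_N$ are linearly independent by Lemma~\ref{lem:zero}. Both statements hold
on $\R^m$ for each large $m$, since a linear relation in one dimension persists in all
lower ones. Placing suitable test data on disjoint subsets of a ball $U\subset\R^m$, we
find $T^2$-invariant metrics $g_r$ on $U\times T^2$, independent of $r$ outside a compact
set, and compactly supported $1$-forms $\alpha_j,\beta_j$, with disjoint supports for
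different $j$, such that the matrices
$$A_{ij}=\partial_{r_j}a_i(g_r)\big|_{r=0}\qquad\text{and}\qquad
B_{ij}=B_{\Psi_i}(g_0;\alpha_j,\beta_j)$$
are invertible.

Let $l=4k$ and $n=m+l+1$. The group $T^2\times\OO(l)$ acts on
$S^n\subset\C^2\times\R^l\times\R^{m-2}$, with an invariant open subset
$U\times T^2\times S^{l-1}$. Give this subset the product of $g_r$ with the round metric
of radius $L$. After shrinking $U$ slightly, extend it to an invariant metric $\hat g_r$
on $S^n$ which does not depend on $r$ elsewhere. Write $y\in S^{l-1}$ as
$(y_1,y_1',\dots,y_k,y_k')$ with $y_j,y_j'\in\R^2$, and let $J$ be the rotation of
$\R^2$ by $\pi/2$. Put
$$\eta^s=\eps\textstyle\sum_j\bigl(y_j\,\alpha_j
+(\cos s_j\,y_j'+\sin s_j\,Jy_j)\,\beta_j\bigr),\qquad g_{r,s}=\hat g_r[\eta^s].$$
For $\mu\in\R^2$, the coefficients of the $\alpha_j$ and $\beta_j$ in
$\mu_1\eta_1^s+\mu_2\eta_2^s$ are $2k$ linear forms on $\R^l$. For every $s$ they are
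pairwise orthogonal and have norm $\eps|\mu|$. Any two such systems are related by an
element of $\OO(l)$, so Proposition~\ref{prop:torus} gives~(i).

By (i), the Jacobian matrix of the map in (ii) is block triangular. Let $v_L$ be the
volume of the sphere of radius $L$. Letting $L$ be large as in the proof of
Proposition~\ref{prop:exchange}, we find that the diagonal blocks at $(r,s)=0$ are
$$\partial_{r_j}a_i=v_L\bigl(A_{ij}+O(1/L)\bigr)+O_L(\eps),\qquad
\partial_{s_j}\Psi_i=\eps^2v_L\bigl(\tfrac1lB_{ij}+O(1/L)\bigr)+O_L(\eps^3).$$
In the second formula there is no term of order $\eps$, because the isometry
$y\mapsto-y$ reverses the sign of $\eps$. Choosing first $L$ large and then $\eps$ small
makes both blocks invertible, and (ii) follows.
\end{proof}

\begin{corollary}\label{cor:poly}
A polynomial in finitely many curvature integrals is audible if and only if it is a
polynomial in the heat invariants.
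\end{corollary}

\begin{proof}
Write it as a polynomial in $a_0,\dots,a_N,\Psi_1,\dots,\Psi_k$. If it is audible, then
by Theorem~\ref{thm:deform} its derivatives with respect to the $\Psi_i$ vanish on an
open set.
\end{proof}

\begin{remark}
(i) For $q\ge2$, the bound $n\ge2q+3$ in Theorem~\ref{thm:main} cannot be lowered to
$n\ge2q$. Indeed, the Chern--Gauss--Bonnet integral of order $2q$ satisfies (c) for
$n=2q$. It does not satisfy (a), being zero on $S^3$ but not on $S^{2q}$. We leave the
cases $n=2q+1$ and $n=2q+2$ open.

(ii) Our results concern the values of curvature integrals. They do not decide whether
the vanishing of $\int|\nabla R|^2$, that is, local symmetry, is audible.
\end{remark}

\section*{Appendix}

\begin{proof}[Proof of Proposition~\ref{prop:quadratic}]
We will use invariance only under those $H$ which have degree at least three.

\smallskip\noindent
\emph{Step 0: Reductions.}
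Let $W_1,\dots,W_l$ be a basis for the span of the functions defined by the cycles
occurring as components in $I$. Write $I=\sum_\nu W^\nu I_\nu$, where no graph of
$I_\nu$ has a cycle as a component. Adding to $\sigma$ a quadratic form $\sigma'$ in new
variables changes $W$ by $W(\sigma')$ and leaves the $I_\nu$ and $\{H,\sigma\}$
unchanged. The vectors $W(\sigma')$ form a semigroup spanning $\R^l$, so they are
Zariski dense. Since $\{H,\sigma\}$ has no quadratic part, each $I_\nu$ is invariant
under our $H$. We may thus assume that there are no cycle components, and have to show
that $I$ is constant.

Suppose not. Let $I^{(k)}$ be the part of $I$ of degree $k$ in $\sigma-\sigma_2$, and let
$k\ge1$ be minimal with $I^{(k)}\ne0$. Let $m\ge3$ be minimal such that $I^{(k)}$ depends
on $\sigma_m$ in some dimension. Put
$$K=\{\,\cdot\,,\sigma_2\},\qquad\Lambda=dI^{(k)}_\sigma\big|_{\cU^2_m},\qquad
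\Lambda'=-d^2I^{(k+1)}_\sigma.$$
Take the parts of degree $k-1$ and $k$ in $dI_\sigma(\{H,\sigma\})=0$, and differentiate
the latter with respect to $\sigma_{m-1}$. This gives
\begin{align}
\Lambda(KH)&=0&&\text{for }H\in\cH_m,\label{eq:A}\\
\Lambda(\{H,\rho\})&=\Lambda'(\rho,KH)
&&\text{for }H\in\cH_3,\ \rho\in\cU^2_{m-1},\text{ if }m\ge4.\label{eq:B}
\end{align}
These hold for all $\sigma$ in all dimensions. We will deduce $\Lambda=0$, contrary to
the choice of $m$.

To \emph{adjoin a pair $(t,s)$ with parameters $(\lambda,w)$} means to introduce a new
coordinate $t$ with momentum $s$ and to add $s(\lambda t+w)$ to $\sigma$. Here
$\lambda\in\R$, and $w$ is a linear form in the other variables. Then $Kt=\lambda t+w$.
Parameters which are not mentioned are zero. We use two simple rules.
\begin{itemize}
\item[(W)] Evaluate $\Lambda$ or $\Lambda'$ on monomials. If these contain altogether
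more factors $s$ than $t$, the value is zero. If they contain equally many, it does not
depend on $w$. If they contain neither, it is the same as before the pair was adjoined.
\item[(P)] Let $\phi_\lambda$ be a linear functional depending polynomially on
$\lambda$, and let $T$ be an endomorphism of its domain. If
$\phi_\lambda\circ(\lambda+T)$ does not depend on $\lambda$, then $\phi_\lambda=0$.
\end{itemize}
The first two statements of (W) follow by substituting $(t/c,cs)$ for $(t,s)$ and letting
$c\to0$. In the third we may then assume $w=0$, in which case an edge carrying the new
index would have to lie in a cycle component. For (P), look at the leading coefficient
of $\phi_\lambda$.

\smallskip\noindent
\emph{Step 1: For an adjoined pair, $L(\rho):=\Lambda(ts\rho)$ vanishes for all
$\rho\in\cU^1_{m-2}$ in the other variables.}

Adjoin pairs $(t_i,s_i)$, $i=1,2,3$, and let $c$ denote a linear form in the other
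variables. We first show that $L$ does not depend on $\lambda$. Use arbitrary
$\lambda_1,\lambda_2$ and $H=t_3(t_1s_1-t_2s_2)$. For $m=3$ let $w_3=c$; then
\eqref{eq:A} gives $\Lambda((t_1s_1-t_2s_2)c)=0$. For $m\ge4$ we have $KH=0$, and
\eqref{eq:B}, applied to $s_3\rho$, gives $\Lambda((t_1s_1-t_2s_2)\rho)=0$. This proves
the independence.

Now use $\lambda_1=\lambda$, $\lambda_2=0$ and $H=t_1t_2c$. For $m=3$ let $w_1=s_2$. Then
\eqref{eq:A} reads
$$\Lambda\bigl(t_1t_2(\lambda+K)c\bigr)+2L(c)=0,$$
and (P) gives $L=0$. For $m\ge4$, apply \eqref{eq:B} to $s_1s_2h$ with
$h\in\cU^0_{m-3}$:
$$2L(ch)+L(t_2s_2\{c,h\})=\Lambda'\bigl(s_1s_2h,\,t_1t_2(\lambda+K)c\bigr).$$
By (P), both sides vanish. Count $(t_3,s_3)$ among the other variables and take $c=s_3$,
$h=t_3h'$. As $\{c,h\}=-h'$, we obtain $L(t_2s_2h')=0$ for all $h'\in\cU^0_{m-4}$. Hence
$L(ch)=0$ for all $c$ and $h$, and these products span $\cU^1_{m-2}$. This completes
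Step~1.

It follows that \eqref{eq:A} holds for all $H\in\cU^1_m$: adjoin a pair and apply it to
$H-ts\divv H$.

\smallskip\noindent
\emph{Step 2.}
For $j\ge0$ adjoin $2j$ pairs by adding
$\sum_{a=1}^j(\kappa_a't_a's_a'+\kappa_a''t_a''s_a''+s_a's_a'')$ to $\sigma$. Put
$$Y=\textstyle\prod_at_a't_a'',\qquad\kappa=\sum_a(\kappa_a'+\kappa_a''),\qquad
r=m-2j,\qquad\Lambda_Y(\rho)=\Lambda(Y\rho)$$
for $\rho\in\cU^2_r$ in the other variables. Choose $j$ maximal such that
$\Lambda_Y\ne0$ for some $\sigma$ and some $\kappa_a',\kappa_a''$. We fix these
parameters, with $\kappa\ne0$ if $j>0$. None of the polynomials chosen below involves
these $2j$ pairs. Applying \eqref{eq:A} to $YH$ and using Step~1, we get
\begin{equation}\label{eq:AY}
\Lambda_Y((\kappa+K)H)=0\qquad\text{for }H\in\cU^1_r.
\end{equation}
In particular, $r\ge1$.

\smallskip\noindent
\emph{Step 3.}
In this step let $m\ge4$ and $r\ge2$. For $\tau\in\cU^1_{r-2}$, adjoin a further pair
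$(t,s)$ with parameter $\lambda$, and put $\phi(Q)=\Lambda'(sY\tau,tQ)$ for quadratic
forms $Q$ in the other variables. By \eqref{eq:B} for $H=tQ$ and by Step~1,
\begin{equation}\label{eq:BY}
\Lambda_Y(Q\tau)=\phi((\lambda+K)Q)\qquad\text{for }Q\in\cH_2.
\end{equation}
For any other adjoined pair $(t_1,s_1)$ we claim:
\begin{itemize}
\item[(a)] $\phi(t_1s_1)=0$ if $\tau$ does not involve this pair.
\item[(b)] $\phi(s_1c)=0$ if $\tau=t_1\tau'$, where $\tau'$ and the linear form $c$ do
not involve it.
\end{itemize}
In both cases we may assume $w_1=0$ by (W). Adjoin one more pair $(t_2,s_2)$.

For (a), equation \eqref{eq:BY} with $Q=t_1s_1-t_2s_2$ and Step~1 show that
$\phi(t_1s_1)=\phi(t_2s_2)$ for all $\lambda_1,\lambda_2$. Now let $w_2=s_1$ and
$Q=t_1t_2$. The left side of \eqref{eq:BY} vanishes by the maximality of $j$, so
$(\lambda+\lambda_1+\lambda_2)\phi(t_1t_2)+2\phi(t_1s_1)=0$. Since $\phi(t_1s_1)$ does
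not depend on $\lambda_2$, we obtain (a) by choosing $\lambda_2=-\lambda-\lambda_1$.

For (b), let $w_2=s_1$ and $Q=t_2c$. Again by maximality,
$\phi(t_2(\lambda_2+\lambda+K)c)+\phi(s_1c)=0$. The last term does not depend on
$\lambda_2$, so it vanishes by (P).

By (a) and Step~1, \eqref{eq:BY} extends to all $Q\in\cU^1_2$ in the same way as
\eqref{eq:A} did.

\smallskip\noindent
\emph{Step 4.}
Fix $\sigma$ with $\Lambda_Y\ne0$, and write $K_0$ for its operator $K$. Let
$w_1,\dots,w_r$ be linear forms in its variables, each of which is either a form in $x$
or a form in $p$. Adjoin pairs $(t_i,s_i)$ with parameters $(\lambda_i,w_i)$. For
$S\subset\{1,\dots,r\}$, let $\nu(S)$ be the number of $i\in S$ for which $w_i$ is a form
in $p$, and put
$$y_S=\prod_{i\in S}w_i\prod_{i\notin S}\lambda_it_i,\qquad
u=\sum_{\nu(S)\le2}\Lambda_Y(y_S),\qquad\ell=\lambda_1+\dots+\lambda_r.$$
For a polynomial in $\lambda_1,\dots,\lambda_r$, let $[\,\cdot\,]_S$ denote the sum of
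those terms in which precisely the $\lambda_i$ with $i\notin S$ occur. By (W) we have
$[u]_S=\Lambda_Y(y_S)$ for $\nu(S)\le2$, and $[u]_S=0$ otherwise. The products
$w_1\cdots w_r$ with at most two forms in $p$ span $\cU^2_r$, so $u\ne0$ for some choice
of the $w_i$. Let $d$ be the largest degree of $u$ over all choices. Fix a choice
attaining it, and let $\bar u\ne0$ be the part of $u$ of degree $d$.

Modulo terms containing some $s_i$ we have
\begin{equation}\label{eq:Ky}
Ky_S\equiv\textstyle\sum_{i\notin S}\lambda_i\,(y_S+y_{S\cup\{i\}})+K_0y_S.
\end{equation}
Let $\nu(S)\le1$. The omitted terms are annihilated by $\Lambda_Y$, by (W) and Step~1.
The sum in \eqref{eq:Ky} is mapped to $[\ell u]_S$. Splitting each $K_0w_i$ into a form in
$x$ and a form in $p$, and using (W), we see that $\Lambda_Y(K_0y_S)$ is a sum of terms
$[u]_S$ belonging to other choices of the $w_i$. So it has degree at most $d$. The part
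of degree $d+1$ of \eqref{eq:AY} for $H=y_S$ is therefore
\begin{equation}\label{eq:top}
[\ell\bar u]_S=0\qquad\text{whenever }\nu(S)\le1.
\end{equation}

This settles the case $m=r=3$. Here \eqref{eq:top} gives
$\ell\bar u=\sum c_i\lambda_i^{d+1}$. For $d\ge1$, no nonzero polynomial of this form is
divisible by $\ell$. For $d=0$, $\bar u$ is a nonzero constant, so
$\nu(\{1,2,3\})\le2$. Then some $S$ with two elements has $\nu(S)\le1$, which
contradicts \eqref{eq:top}.

\smallskip\noindent
\emph{Step 5.}
In the remaining cases, either $r=1$ or Step~3 applies. Write
$\bar u=\sum_ac(a)\lambda^a/a!$ in multi-index notation, and let
$S(a)=\{i\mid a_i=0\}$. We claim:
\begin{itemize}
\item[($*$)] If $i\ne i'$ and $\nu(S(a)\setminus\{i,i'\})\le1$, then $c(a)$ does not
change when $a_i,a_{i'}$ are replaced by other exponents with the same sum.
\end{itemize}
For $r=1$ there is nothing to prove. Otherwise we may assume $\{i,i'\}=\{1,2\}$. Let
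$S'=S(a)\setminus\{1,2\}$. For $S\subset\{1,2\}$ write $y_{S\cup S'}=Q_S\tau$, where
$Q_S$ consists of the first two factors; then $\tau\in\cU^1_{r-2}$. With $\phi$ as in
Step~3, put $\psi=\sum_S\phi(Q_S)$. This is a polynomial in $\lambda_1,\dots,\lambda_r$
and in the parameter of the pair $(t,s)$, which we now call $\lambda_0$.

For $S\ne\{1,2\}$ we have $Q_S\in\cU^1_2$, so \eqref{eq:BY} applies. We expand $KQ_S$ as
in \eqref{eq:Ky}. The terms containing some $s_i$ are annihilated by $\phi$, by (W), (a)
and (b). Summing over $S$, we obtain
\begin{equation}\label{eq:pair}
\textstyle\sum_S[u]_{S\cup S'}
=(\lambda_0+\lambda_1+\lambda_2)\,\psi+\sum_S\phi(K_0Q_S)+\chi,
\end{equation}
where the polynomial $\chi$ accounts for $S=\{1,2\}$ and involves neither $\lambda_1$ nor
$\lambda_2$.

Equation \eqref{eq:pair} holds for all choices of $w_1,w_2$. Let $d'$ be the largest
degree of $\psi$ over these choices. As in Step~4, $\sum_S\phi(K_0Q_S)$ has degree at
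most $d'$. If $d'\ge d$, then for a choice attaining $d'$, the terms of degree $d'+1$ in
\eqref{eq:pair} would give a nonzero multiple of $\lambda_0+\lambda_1+\lambda_2$ which
does not involve $\lambda_1$. So $d'<d$. Now take the terms of degree $d$ in
\eqref{eq:pair} and put $\lambda_0=-\lambda_1-\lambda_2$. This shows that
$\sum_S[\bar u]_{S\cup S'}$ depends on $\lambda_1,\lambda_2$ only through their sum,
which is ($*$).

Finally, choose $a$ with $c(a)\ne0$. Then $\nu(S(a))\le2$, so there is an $i$ such that
$b=a+e_i$ satisfies $\nu(S(b))\le1$. By ($*$), $c(b-e_{i'})=c(a)$ for all $i'$ with
$b_{i'}>0$. The coefficient of $\lambda^b/b!$ in $\ell\bar u$ is thus
$$\textstyle\sum_{i'}b_{i'}\,c(b-e_{i'})=(d+1)\,c(a)\ne0.$$
This contradicts \eqref{eq:top}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} T.~Arias-Marco, D.~Schueth, \emph{Inaudibility of sixth order curvature
invariants}, arXiv:1506.02447.
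\bibitem{FG} H.~D.~Fegan, P.~Gilkey, \emph{Invariants of the heat equation}, Pacific
J.~Math. \textbf{117} (1985), 233--254.
\bibitem{Gi} P.~Gilkey, \emph{Invariance theory, the heat equation, and the
Atiyah--Singer index theorem}, 2nd ed., CRC Press, 1995.
\bibitem{Go1} C.~S.~Gordon, \emph{Isospectral closed Riemannian manifolds which are not
locally isometric, II}, Contemp. Math. \textbf{173} (1994), 121--131.
\bibitem{Go2} C.~S.~Gordon, \emph{Isospectral deformations of metrics on spheres},
Invent. Math. \textbf{145} (2001), 317--331.
\bibitem{GGSWW} C.~S.~Gordon, R.~Gornet, D.~Schueth, D.~L.~Webb, E.~N.~Wilson,
\emph{Isospectral deformations of closed Riemannian manifolds with different scalar
curvature}, Ann. Inst. Fourier \textbf{48} (1998), 593--607.
\bibitem{GS} C.~S.~Gordon, Z.~I.~Szab\'o, \emph{Isospectral deformations of negatively
curved Riemannian manifolds with boundary which are not locally isometric}, Duke
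Math.~J. \textbf{113} (2002), 355--383.
\bibitem{Gr} A.~Gracia-Saz, \emph{The symbol of a function of a pseudodifferential
operator}, Ann. Inst. Fourier \textbf{55} (2005), 2257--2284.
\bibitem{GPU} V.~Guillemin, T.~Paul, A.~Uribe, \emph{``Bottom of the well''
semi-classical trace invariants}, arXiv:math/0608617.
\bibitem{GW} V.~Guillemin, Z.~Wang, \emph{Semiclassical spectral invariants for
Schr\"odinger operators}, arXiv:0905.0919.
\bibitem{Mo} J.~Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math.
Soc. \textbf{120} (1965), 286--294.
\bibitem{S1} D.~Schueth, \emph{Continuous families of isospectral metrics on simply
connected manifolds}, Ann. of Math. \textbf{149} (1999), 287--308.
\bibitem{S2} D.~Schueth, \emph{Isospectral manifolds with different local geometries},
J.~Reine Angew. Math. \textbf{534} (2001), 41--94.
\bibitem{S3} D.~Schueth, \emph{Isospectral metrics on five-dimensional spheres},
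J.~Differential Geom. \textbf{58} (2001), 87--111; arXiv:math/0102126.
\end{thebibliography}

\end{document}
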